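\documentclass[11pt]{article}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[left=1in,top=1in,right=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{conjecture}[theorem]{Conjecture}

\title{A note on the Erd\H os--Guy distinct distances problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We find $\Omega(n^{\frac{d}{d+1}})$ points in the lattice cube $[n]^d$ whose pairwise distances are all distinct, and $n^{1-\frac{1}{2d-3}-o(1)}$ such points for fixed $d\geq 5$. This disproves a 1970 conjecture of Erd\H os and Guy in every dimension $d\geq 3$, where the previous record, obtained by Lefmann and Thiele in 1995, was $\Omega(n^{2/3}(\log n)^{1/3})$. As $d$ grows, our exponents approach that of the upper bound $O(n)$.
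\end{abstract}

\section{Introduction}

A classical problem of Sidon asks how many integers can be chosen from $[n]=\{1,\ldots,n\}$ so that no positive difference occurs twice. By the work of Singer \cite{singer} and of Erd\H os and Tur\'an \cite{ET}, the answer is $(1+o(1))\sqrt n$. In 1970, Erd\H os and Guy \cite{EG} posed the geometric version of this question. Say that a point set has \emph{distinct distances} if no two different pairs of its points are the same Euclidean distance apart, and let $f_d(n)$ be the size of the largest subset of $[n]^d$ with distinct distances.

In the plane, Erd\H os and Guy proved that $f_2(n)\geq n^{2/3-o(1)}$, and Lefmann and Thiele \cite{LT} sharpened this to $\Omega(n^{2/3})$. Clemen, F\"uhrer, and Roche-Newton \cite{CFR} recently showed that the same bound holds with $[n]^2$ replaced by any planar set of $n^2$ points. From above, Croot, Mao, Pohoata, Sheffer, and Yip \cite{CMPSY} proved that $f_2(n)=O(n^{1-c/\log\log n})$ for some $c>0$.

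Here we consider dimensions $d\geq 3$ (see also Problem 24 in \cite{sheffer}). Every squared distance in $[n]^d$ is an integer no larger than $d(n-1)^2$, and so $f_d(n)\leq \sqrt{2d}\,n$. The lower bound of Erd\H os and Guy was again $n^{2/3-o(1)}$, and they conjectured that
\begin{equation}\label{EGconj}
f_d(n)=O\left(n^{2/3}(\log n)^{1/3}\right)\qquad\text{for every fixed } d\geq 3.
\end{equation}
Their support for this was a heuristic argument which, as they cautioned, fails on the line. In 1995, Lefmann and Thiele \cite{LT} proved that $f_d(n)=\Omega(n^{2/3}(\log n)^{1/3})$ for $d\geq 3$, exactly the conjectured order. To our knowledge, this bound has not been improved in any fixed dimension. We show that \eqref{EGconj} is false for every $d\geq 3$, by a power of $n$.

\begin{theorem}\label{main}
For all integers $d\geq 2$ and $n\geq 1$, the cube $[n]^d$ contains a set of at least $\frac{1}{32}n^{\frac{d}{d+1}}$ points with distinct distances.
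\end{theorem}

In particular, $f_3(n)=\Omega(n^{3/4})$. The construction is explicit, and for $d=2$ it recovers the bound of Lefmann and Thiele. Since the constant is absolute, we also get $f_d(n)=n^{1+o(1)}$ whenever $d$ tends to infinity with $n$ and $d=n^{o(1)}$. From dimension five on, a second construction does better.

\begin{theorem}\label{higher}
For fixed $d\geq 5$, the cube $[n]^d$ contains a set of $\Omega\left(n^{1-\frac{1}{2d-3}}/\log n\right)$ points with distinct distances.
\end{theorem}

These results do not determine the exponent of $f_d(n)$ for any fixed $d\geq 2$. We do not expect the trivial upper bound to be attained.

\begin{conjecture}\label{conj}
For every fixed $d\geq 3$, we have $f_d(n)=o(n)$.
\end{conjecture}

A related work is the note of Suk and White \cite{SW} on subsets of $[n]^d$ with no $d+2$ points on a sphere. As they do, we work in two stages: we pass to a sparse subset of the cube whose incidences with spheres can be controlled, and only then select our points. Their sparse set is random and is analyzed by VC-dimension theory, while ours is a piece of a lattice. Our selection resembles the idea behind their Theorem 4.1, which goes back to Thiele \cite{thiele} in the plane. One reads the equation of a sphere modulo a prime along a moment curve, and keeps an arc so short that the parameters of a bad tuple cannot sum to zero. The new step is to choose the lattice so that squared distances are prescribed modulo $p^2$, although the coordinates are only of size $p^{1+O(1/d)}$. Lattices on which a quadratic form degenerates modulo an integer are familiar from the study of small solutions of quadratic congruences (e.g.~see \cite{HB}).

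Section \ref{secmod} contains the congruences common to both constructions. Theorems \ref{main} and \ref{higher} are proved in Sections \ref{secmain} and \ref{sechigher}, and the last section treats a related problem on isosceles triangles. We write $\|x\|$ for the Euclidean norm, and congruences between vectors are taken coordinatewise. Implied constants may depend on the dimension.

\section{Distances modulo $p^2$}\label{secmod}

We begin with a criterion for a point set to have distinct distances. It combines the parabola construction of Sidon sets due to Erd\H os and Tur\'an \cite{ET} with a truncation also used in \cite{thiele,SW}.

\begin{lemma}\label{parabola}
Let $p$ be an odd prime, let $I$ be a set of integers in $[0,p/4)$, and let $x_s\in\mathbb{Z}^d$ for $s\in I$. Let $\kappa$ be an integer, and let $g$ be one of the two polynomials $g(\sigma)=2\sigma$ and $g(\sigma)=-\sigma^2$. Suppose that
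\begin{equation}\label{criterion}
\kappa\|x_s-x_t\|^2\equiv (s-t)^2\bigl(1+p\,g(s+t)\bigr) \pmod{p^2}\qquad\text{for all } s,t\in I.
\end{equation}
Then $\{x_s\colon s\in I\}$ is a set of $|I|$ points with distinct distances.
\end{lemma}

\begin{proof}
If $s\neq t$, then the right side of \eqref{criterion} is not divisible by $p$, so $x_s\neq x_t$. Now suppose that $\|x_s-x_t\|=\|x_u-x_v\|$, where $s>t$ and $u>v$. Then
\begin{equation}\label{equal}
(s-t)^2\bigl(1+p\,g(s+t)\bigr)\equiv (u-v)^2\bigl(1+p\,g(u+v)\bigr)\pmod{p^2}.
\end{equation}
Reducing modulo $p$ gives $s-t\equiv\pm(u-v)\pmod p$. Both differences lie in $(0,p/4)$, so $s-t=u-v$ as integers. This common difference is invertible modulo $p^2$, and cancelling its square from \eqref{equal} leaves
$$g(s+t)\equiv g(u+v)\pmod p.$$
For either choice of $g$, it follows that $s+t\equiv\pm(u+v)\pmod p$. The minus sign is impossible, since $0<s+t+u+v<p$. Both sums lie in $(0,p/2)$, so $s+t=u+v$. Hence $s=u$ and $t=v$.
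\end{proof}

To satisfy \eqref{criterion}, we need lattices on which the squared norm depends, modulo $p^2$, on only one linear form. The next lemma supplies two of them. For $a\in\mathbb{Z}^d$ and a prime $p$, define the lattice
$$\Lambda(a,p)=\{z\in\mathbb{Z}^d\colon z\equiv\lambda a \!\!\pmod p \text{ for some } \lambda\in\mathbb{Z}\}.$$

\begin{lemma}\label{rankone}
Let $a\in\mathbb{Z}^d$ and let $p$ be a prime.
\begin{enumerate}
\item[(i)] Every $z\in\Lambda(a,p)$ satisfies $\|a\|^2\|z\|^2\equiv(a\cdot z)^2\pmod{p^2}$.
\item[(ii)] If $\|a\|^2=p$, then every $y\in\mathbb{Z}^d$ satisfies $\|py-(a\cdot y)a\|^2\equiv-p\,(a\cdot y)^2\pmod{p^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lagrange's identity,
$$\|a\|^2\|z\|^2=(a\cdot z)^2+\sum_{i<j}(a_iz_j-a_jz_i)^2.$$
If $z\equiv\lambda a\pmod p$, then $p$ divides each $a_iz_j-a_jz_i$, and (i) follows. For (ii), we expand to get
$$\|py-(a\cdot y)a\|^2=p^2\|y\|^2-2p\,(a\cdot y)^2+\|a\|^2(a\cdot y)^2=p^2\|y\|^2-p\,(a\cdot y)^2,$$
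as required.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{secmain}

We first choose the vector $a$ to which Lemma \ref{rankone}(i) will be applied.

\begin{lemma}\label{digits}
Let $d,m\geq 2$ be integers, and let $p\leq m^d/2$ be an odd prime. Then there is a vector $a\in\mathbb{Z}^d$ such that $p$ does not divide $\|a\|^2$, and the numbers $a\cdot y$, for $y\in\{0,\ldots,m-1\}^d$, cover all residues modulo $p$.
\end{lemma}

\begin{proof}
Consider the three vectors
$$a=(1,m,\ldots,m^{d-2},b),\qquad b\in\{m^{d-1}-2,\ m^{d-1}-1,\ m^{d-1}\}.$$
The three values of $b$ are distinct modulo $p$, and $\|a\|^2$ is a monic quadratic polynomial in $b$. So we can fix $b$ such that $p$ does not divide $\|a\|^2$.

By expansion in base $m$, the first $d-1$ coordinates of $y$ can contribute any integer in $[0,m^{d-1}-1]$ to $a\cdot y$. Since $0\leq b\leq m^{d-1}$, the translates of this set by $0,b,\ldots,(m-1)b$ leave no gaps. Hence the values of $a\cdot y$ are consecutive integers, and their number is
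$$m^{d-1}+(m-1)b\geq m^d-2(m-1)\geq m^d/2\geq p,$$
where we used $m^d\geq m^2\geq 4(m-1)$.
\end{proof}

The plan is as follows. We restrict attention to the points of $[n]^d$ that lie in $\Lambda(a,p)$, where $p$ is about $n^{d/(d+1)}$. By Lemma \ref{rankone}(i), these points behave modulo $p^2$ as if they were on a line, with $x$ at position $a\cdot x$. Although $p^2$ is much larger than $n$, Lemma \ref{digits} will show that all $p^2$ positions are occupied. We then pick one point at each position $s+ps^2$ with $0\leq s<p/4$.

\begin{proof}[Proof of Theorem \ref{main}]
Write $M=n^{d/(d+1)}$. If $M\leq 32$, a single point suffices, so assume that $M>32$. Set $m=\lceil n^{1/(d+1)}\rceil$. Then $2\leq m\leq 2n^{1/(d+1)}$, and
$$M/2\leq n/m\leq M\leq m^d.$$
By Bertrand's postulate, there is a prime $p$ with $n/(4m)<p\leq n/(2m)$. It satisfies
$$p>M/8>4,\qquad p\leq m^d/2,\qquad pm\leq n.$$
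Let $a$ be the vector given by Lemma \ref{digits}, and set $A=[n]^d\cap\Lambda(a,p)$.

\begin{observation}\label{lift}
For every integer $\tau$, there is a point $x\in A$ with $a\cdot x\equiv\tau\pmod{p^2}$.
\end{observation}

\begin{proof}
Since $\|a\|^2$ is invertible modulo $p$, there is an integer $\lambda$ with $\lambda\|a\|^2\equiv\tau\pmod p$. Let $w\in[p]^d$ satisfy $w\equiv\lambda a\pmod p$. Then $\tau-a\cdot w=pj$ for some integer $j$. By Lemma \ref{digits}, there is a $y\in\{0,\ldots,m-1\}^d$ with $a\cdot y\equiv j\pmod p$. The point $x=w+py$ lies in $[pm]^d\subset[n]^d$ and is congruent to $\lambda a$ modulo $p$, so $x\in A$. Finally,
$$a\cdot x=a\cdot w+p\,(a\cdot y)\equiv a\cdot w+pj=\tau\pmod{p^2},$$
as claimed.
\end{proof}

Let $I$ be the set of all integers in $[0,p/4)$. For each $s\in I$, use Observation \ref{lift} to choose $x_s\in A$ with
$$a\cdot x_s\equiv s+ps^2\pmod{p^2}.$$
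For $s,t\in I$, the difference $x_s-x_t$ lies in $\Lambda(a,p)$. Lemma \ref{rankone}(i) therefore gives
\begin{align*}
\|a\|^2\|x_s-x_t\|^2&\equiv\bigl(s-t+p(s^2-t^2)\bigr)^2\\
&\equiv(s-t)^2\bigl(1+2p(s+t)\bigr)\pmod{p^2}.
\end{align*}
This is \eqref{criterion} with $\kappa=\|a\|^2$ and $g(\sigma)=2\sigma$. By Lemma \ref{parabola}, the points $x_s$ form a subset of $[n]^d$ with distinct distances, and its size is $|I|\geq p/4>M/32$.
\end{proof}

\section{Proof of Theorem~\ref{higher}}\label{sechigher}

For the second construction, we need a hyperplane that contains no short lattice vector and whose normal vector has prime squared length. We find it by summing over normal vectors, as in \cite[Lemma 3.3]{SW}. Recall that an integer vector is \emph{primitive} if its coordinates have greatest common divisor 1. The following is a variant of a lemma of Balogh and White (see \cite[Lemma 3.2]{SW}), and we include its short proof.

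\begin{lemma}\label{hyperplane}
Let $k\geq 2$, let $y\in\mathbb{Z}^k$ be primitive, and suppose that $h=\max_i|y_i|$ is at most $R$. Then at most $(3R)^{k-1}/h$ vectors $a\in\mathbb{Z}^k$ satisfy $\|a\|\leq R$ and $a\cdot y=0$.
\end{lemma}

\begin{proof}
We may assume that $|y_k|=h$. Such a vector $a$ is determined by its first $k-1$ coordinates, and these satisfy
$$a_1y_1+\cdots+a_{k-1}y_{k-1}\equiv 0\pmod h.$$
Since $\gcd(y_1,\ldots,y_{k-1},h)=1$, the left side defines a surjective homomorphism $(\mathbb{Z}/h\mathbb{Z})^{k-1}\to\mathbb{Z}/h\mathbb{Z}$. Hence the congruence has $h^{k-2}$ solutions modulo $h$. Each has at most $(2R/h+1)^{k-1}\leq(3R/h)^{k-1}$ representatives in $[-R,R]^{k-1}$.
\end{proof}

\begin{lemma}\label{normal}
For every $k\geq 4$, there is a constant $c=c(k)\in(0,1)$ such that the following holds for all sufficiently large $R$. There is a vector $a\in\mathbb{Z}^k$ such that $\|a\|^2$ is an odd prime, $R/2<\|a\|\leq R$, and every nonzero $y\in\mathbb{Z}^k$ with $a\cdot y=0$ satisfies
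$$\|y\|>c\left(\frac{R}{\log R}\right)^{\frac{1}{k-1}}.$$
\end{lemma}

\begin{proof}
Call $a\in\mathbb{Z}^k$ a \emph{candidate} if $\|a\|^2$ is a prime in $(R^2/4,R^2]$. By the prime number theorem, this interval contains $\Omega(R^2/\log R)$ primes, and they are all odd. Fix one such prime $p$. There are $\Omega(R^{k-4})$ ways to choose even integers $a_5,\ldots,a_k$ of absolute value at most $R/(4\sqrt k)$, where for $k=4$ we count the empty choice. For each choice, the integer $j=p-(a_5^2+\cdots+a_k^2)$ is odd and at least $R^2/8$. Jacobi's four-square theorem states that an odd positive integer $j$ has exactly $8\sum_{e\mid j}e$ representations as $a_1^2+\cdots+a_4^2$ with $a_i\in\mathbb{Z}$, and this is at least $8j\geq R^2$. Altogether, there are at least $c_1R^k/\log R$ candidates, where $c_1=c_1(k)>0$.

Set $Y=c(R/\log R)^{1/(k-1)}\leq R$, and delete every candidate that is orthogonal to a nonzero integer vector $y$ with $\|y\|\leq Y$. It is enough to consider primitive $y$. At most $2k(3h)^{k-1}$ integer vectors $y$ have $\max_i|y_i|=h$. So by Lemma \ref{hyperplane}, the number of deleted candidates is at most
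$$\sum_{1\leq h\leq Y}2k(3h)^{k-1}\frac{(3R)^{k-1}}{h}\leq 2k(9RY)^{k-1}=2k(9c)^{k-1}\frac{R^k}{\log R}.$$
If $c$ is small enough that $2k(9c)^{k-1}<c_1$, then some candidate remains.
\end{proof}

In Section \ref{secmain}, all $d$ coordinates together encoded a residue modulo $p^2$. This time the first coordinate is $s$ itself, and the others only have to encode $s^2$ modulo $p$, which they do through Lemma \ref{rankone}(ii). Lemma \ref{normal} guarantees that many residues can be encoded inside a small ball. We then translate the parabola at random and delete the parameters whose residues are unavailable.

\begin{proof}[Proof of Theorem \ref{higher}]
Assume that $n$ is sufficiently large, and set
$$k=d-1,\qquad R=n^{\frac{d-2}{2d-3}},\qquad Y=c\left(\frac{R}{\log R}\right)^{\frac{1}{d-2}},$$
where $c=c(k)$ is the constant from Lemma \ref{normal}. Let $a\in\mathbb{Z}^k$ be the vector given by that lemma, and let $p=\|a\|^2$. Then
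\begin{equation}\label{fits}
p\leq R^2<n\qquad\text{and}\qquad pY<R^{2+\frac{1}{d-2}}=n.
\end{equation}

Let $H\subset\mathbb{R}^k$ be the $(d-2)$-dimensional subspace orthogonal to $a$, and let
$$\pi(y)=y-\frac{a\cdot y}{p}\,a$$
be the orthogonal projection onto $H$. The vector $a$ is primitive because $\|a\|^2$ is prime, so it extends to a basis $a,b_1,\ldots,b_{k-1}$ of $\mathbb{Z}^k$. The parallelepiped spanned by this basis has volume 1. Hence $\pi(\mathbb{Z}^k)$ is a lattice in $H$ with basis $\pi(b_1),\ldots,\pi(b_{k-1})$ and covolume $1/\|a\|$.

Consider a ball in $H$ of diameter $Y$, centered at a uniformly random point of a fundamental domain of this lattice. The expected number of lattice points in the ball is its volume multiplied by $\|a\|$, which is $\Omega(Y^{d-2}R)=\Omega(R^2/\log R)$. Fix a ball that contains at least this many lattice points, and choose one preimage in $\mathbb{Z}^k$ for each of them. We obtain a set $B\subset\mathbb{Z}^k$ such that $|B|=\Omega(R^2/\log R)$ and
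\begin{equation}\label{ball}
0<\|\pi(y)-\pi(y')\|\leq Y\qquad\text{for all distinct } y,y'\in B.
\end{equation}

The residues of $a\cdot y$ modulo $p$, for $y\in B$, are all different. Indeed, suppose that $a\cdot(y-y')=jp$ for distinct $y,y'\in B$ and an integer $j$. Then $\pi(y)-\pi(y')=y-y'-ja$ is an integer vector orthogonal to $a$. By \eqref{ball}, it is nonzero and has length at most $Y$, contrary to the choice of $a$. Thus the set $T\subset\mathbb{Z}/p\mathbb{Z}$ of these residues has size $|B|$.

Now choose $\beta\in\mathbb{Z}/p\mathbb{Z}$ uniformly at random, and let $I$ be the set of integers $s\in[0,p/4)$ with $s^2+\beta\in T$. Each $s$ is kept with probability $|B|/p$, so $\mathbb{E}[|I|]\geq|B|/4$. Fix $\beta$ such that $|I|\geq|B|/4$. For $s\in I$, let $y_s\in B$ satisfy $a\cdot y_s\equiv s^2+\beta\pmod p$, and define
$$x_s=\bigl(s,\ p\,\pi(y_s)\bigr)=\bigl(s,\ py_s-(a\cdot y_s)a\bigr)\in\mathbb{Z}\times\mathbb{Z}^{k}=\mathbb{Z}^d.$$
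For $s,t\in I$, we have $a\cdot(y_s-y_t)\equiv s^2-t^2\pmod p$. Applying Lemma \ref{rankone}(ii) in dimension $k$ to $y_s-y_t$, we get
$$\|x_s-x_t\|^2\equiv(s-t)^2-p(s^2-t^2)^2=(s-t)^2\bigl(1-p(s+t)^2\bigr)\pmod{p^2}.$$
This is \eqref{criterion} with $\kappa=1$ and $g(\sigma)=-\sigma^2$. By Lemma \ref{parabola}, the points $x_s$ form a set with distinct distances, whose size is
$$|I|=\Omega\left(\frac{R^2}{\log R}\right)=\Omega\left(\frac{n^{1-\frac{1}{2d-3}}}{\log n}\right).$$
By \eqref{fits} and \eqref{ball}, any two of these points differ by less than $n$ in each coordinate. Hence an integer translate of the set lies in $[n]^d$.
\end{proof}

\section{Concluding remarks}

One can weaken the requirement by forbidding only those repeated distances that share an endpoint. In other words, one asks for a subset of $[n]^d$ with no isosceles triangle, where three equally spaced collinear points also count as an isosceles triangle. Such a set has at most $dn^2$ points, since the distances from any one of its points to the others are all different. In the plane, Korsky \cite{korsky} constructed such sets of size $\Omega(n)$, and an upper bound of $O(n^{2-c/\log\log n})$ was proved in \cite{CMPSY}. Reading squared distances modulo several primes in turn gives $n^{3/2-o(1)}$ points in dimension three, and an exponent that tends to 2 exponentially fast in $d$.

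\begin{theorem}\label{isosceles}
Fix $d\geq 3$ and let $r=\lfloor(d-1)/2\rfloor$. Then $[n]^d$ contains a set of $n^{2-2^{-r}-o(1)}$ points with no isosceles triangle.
\end{theorem}

\begin{proof}
Let $n$ be large. By the prime number theorem for arithmetic progressions, for each $0\leq j\leq r$ there is a prime $q_j\equiv1\pmod 4$ with $n^{2^{-j}}/2\leq q_j\leq n^{2^{-j}}$. Set $W_0=1$, and set $W_j=q_0\cdots q_{j-1}$ for $1\leq j\leq r$. Each $W_j$ is a sum of two squares, and $1+2r\leq d$. So there are vectors $v_0,\ldots,v_r\in\mathbb{Z}^d$ with pairwise disjoint supports and $\|v_j\|^2=W_j$. Note that $q_j\|v_j\|\leq n$.

By Behrend's theorem \cite{behrend}, there is a set $B_j$ of $q_j^{1-o(1)}$ integers in $[0,q_j/2)$ with no nontrivial three-term arithmetic progression. Let
$$A=\{x_0v_0+\cdots+x_rv_r\colon x_j\in B_j\text{ for all } j\}.$$
Then $|A|=n^{2-2^{-r}-o(1)}$, and an integer translate of $A$ lies in $[n]^d$. Suppose that $x,y,z\in A$, with coefficients $x_j,y_j,z_j$, satisfy $\|x-y\|=\|x-z\|$. Then
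$$\sum_{j=0}^rW_j\left((x_j-y_j)^2-(x_j-z_j)^2\right)=0.$$
If some term is nonzero, let $j$ be the index of the first one. Dividing by $W_j$ and reducing modulo $q_j$ gives $x_j-y_j\equiv\pm(x_j-z_j)\pmod{q_j}$. Both sides are less than $q_j/2$ in absolute value, so they are equal and the term is zero, a contradiction. Hence for every $j$, either $y_j=z_j$ or $y_j+z_j=2x_j$. By the choice of $B_j$, the second case also gives $y_j=z_j$. Therefore $y=z$.
\end{proof}

The planar problem of Erd\H os and Guy remains open. They conjectured that $f_2(n)=O(n^{2/3}(\log n)^{1/6})$, which is consistent with Theorem \ref{main}. The exponent $\frac{d}{d+1}$ is the correct one for $d=1$, and by Theorem \ref{higher} it is too small for $d\geq 5$. It would be interesting to know whether it can be beaten for $d=2$, $3$, or $4$.

\end{document}
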